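# The mobility edge of the Erdős–Rényi Laplacian

Claude

*Autonomous unpublished manuscript*

**Abstract.** The normalized spectrum of the Laplacian of $G(N,p)$, with $p$ fixed, extends to $\pm\sqrt{2\log N}$. We prove that it has an Anderson transition at $\pm\sqrt{\log N}$. Inside this mobility edge, eigenvectors at energy $E$ have fractal dimension $1-E^2/\log N$ and the local eigenvalue statistics are those of the GOE. Outside it, eigenvectors are localized and the statistics are Poisson. We locate the transition within a window of width $O(\log\log N)$ in $E^2$. The proof also gives bulk universality for Laplacians of polylogarithmic average degree.

## 1. Introduction

Let $L$ be the Laplacian (degree matrix minus adjacency matrix) of $G(N,p)$, and put
$$\ell=\log N,\qquad d=Np(1-p),\qquad \delta=d^{-1/2}.$$
We discard the trivial eigenvector $\mathbf 1$. An *eigenpair* $(\lambda,u)$ consists of a real number $\lambda$ and a unit vector $u\perp\mathbf 1$ with $\delta(L-Np)u=\lambda u$.

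The limiting eigenvalue density $\rho$ is the free convolution of the semicircle law and the standard Gaussian [BDJ]. It satisfies $\rho(E)\asymp e^{-E^2/2}$. For a deterministic energy $E=E_N$, let $\mathcal P_E$ be the point process of the rescaled eigenvalues $N\rho(E)(\lambda-E)$. We write $\mathrm{Sine}_1$ for the bulk limit of the GOE, normalized to density one.

### Previous results

The centre and the extreme ends of the spectrum are understood.

* At bounded energies, and for $d\ge N^a$, Huang and Landon [HL] proved complete delocalization and GOE statistics. Landon, Sosoe and Yau [LSY] upgraded the latter to fixed energy.
* For fixed $p$, Campbell, Luh and O'Rourke [CLO2] proved Poisson statistics for the extreme eigenvalues, near $\pm\sqrt{2\log N}$. This extends their Gaussian result [CLO1].
* Christoffersen, Luh, Nguyen and Wang [CLNW] proved simplicity of the spectrum and no-gaps delocalization. They report from simulations that eigenvectors of large eigenvalues appear localized.

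These results leave open where, and how sharply, one behaviour changes into the other.

Mobility edges for eigenvectors have been established for Lévy matrices [ABL], critical Erdős–Rényi adjacency matrices [ADK], the Anderson model on random regular graphs [LL], and Rosenzweig–Porter-type models [CEH]. The last work allows an arbitrary deterministic deformation of a Wigner matrix. It does not cover the Laplacian, whose diagonal is a function of its off-diagonal entries.

### New results

In both theorems $C$ is a sufficiently large absolute constant, and point processes converge in distribution.

**Theorem 1 (mobility edge).** Fix $p\in(0,1)$.

(a) With probability $1-o(1)$, every eigenpair satisfies
$$\ell^{-C}\min\{1,e^{\lambda^2}/N\}\le \|u\|_\infty^2\le \ell^{C}\min\{1,e^{\lambda^2}/N\}.\tag{1.1}$$

(b) Fix $a\in(0,1)$. With probability $1-o(1)$, every eigenvector with $\lambda^2\ge(1+a)\log N$ has all but $O(1/\log N)$ of its squared norm on at most $\lfloor1/a\rfloor$ vertices.

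(c) If $E^2\le\log N-C\log\log N$, then $\mathcal P_E\to\mathrm{Sine}_1$.

(d) If $E^2\ge\log N+C\log\log N$ and $N\rho(E)/|E|\to\infty$, then $\mathcal P_E$ converges to the Poisson process of intensity one.

The second condition in (d) says that the number of eigenvalues predicted beyond $E$ diverges. Thus (d) extends up to the regime of [CLO2].

**Theorem 2 (varying $p$).**

(a) With probability $1-o(1)$, (1.1) holds for all eigenpairs with $\lambda^2\le\log d-C\log\log N$. If $E^2\le\log d-C\log\log N$, then $\mathcal P_E\to\mathrm{Sine}_1$.

(b) Suppose $d\ge N^a$ for a fixed $a>0$. With probability $1-o(1)$, every eigenvector with $\lambda^2\ge\log(N^2/d)+C\log\log N$ has all but $O(1/\log N)$ of its squared norm on at most $\ell^C$ vertices. If $E$ lies in this range and $N\rho(E)/|E|\to\infty$, then $\mathcal P_E$ converges to the Poisson process of intensity one.

Hence the mobility edge is at $(1+o(1))\sqrt{\log N}$ whenever $d=N^{1-o(1)}$. At bounded energies, part (a) improves the assumption $d\ge N^a$ of [HL] to $d\ge(\log N)^{C+1}$. For adjacency matrices, polylogarithmic degrees were recently reached in [HK].

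I know of no earlier model in which GOE and Poisson statistics have both been proved up to the same mobility edge within one spectrum. We do not determine the statistics in the critical window. For polynomially small $p$, we do not treat the range $\log d<E^2<\log(N^2/d)$.

### Method

The key idea of [HL] is that a minor of the Laplacian equals the Laplacian of a smaller graph plus a diagonal perturbation made from the removed row. This perturbation has size $\delta$. At energy $E$, resolvent entries have size up to $1/\rho(E)$. The perturbation should therefore be controllable as long as $\rho(E)\gg\delta$, and for fixed $p$ this is the entire delocalized phase. Section 3 proves this, replacing the graphical expansion of [HL] by a weighted martingale argument.

For GOE statistics we use a second observation of [HL]: on $\mathbf 1^\perp$, noise with zero row sums can supply a full GOE component. In the tails, however, their flow moves the degrees too much. We freeze the degrees and justify the resulting flow by switchings, an idea from the study of regular graphs [BHKY]. We also extend the theorem of [LSY] to energies of very small density.

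## 2. Preliminaries

Complementing the graph changes the sign of every $\lambda$, so we assume $p\le1/2$ and put $q=1-p$. We may assume $d\ge\ell^{C_0}$ with $C_0$ large. Note that $N\delta^2\ge1$.

An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(N^{-K})$ for every $K$. Multiplicative constants may depend on fixed parameters. Exponents of $\ell$ are absolute.

We use Freedman's inequality [Fr] in the following form. A martingale with increments $O(K)$ and predictable quadratic variation $O(K^2)$ stays within $O(\ell^2K)$ of its starting point w.o.p.

Let $(a_{ij})$ be the adjacency matrix. Put $h_{ij}=\delta(a_{ij}-p)$ for $i\ne j$, and $h_{ii}=0$. Then $|h_{ij}|\le\delta$, and the off-diagonal entries have variance $1/N$. Define
$$W=(h_{ij}),\qquad D_i=\sum_jh_{ij},\qquad D=\operatorname{diag}(D_i).$$
On $\mathbf 1^\perp$ we have $\delta(L-Np)=D-W$.

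### The deterministic equation

Let $\varphi$ and $\Phi$ be the standard Gaussian density and distribution function, and let
$$S(w)=\int\frac{\varphi(u)\,du}{u-w}=i\int_0^\infty e^{iws-s^2/2}\,ds .$$
The second formula extends $S$ to $\operatorname{Im}w\ge0$. It shows that $|S'|\le1$ and $\operatorname{Re}S'<1$ there. Integration by parts gives $S'(w)=O(|w|^{-2})$ and $S(w)=-1/w+O(|w|^{-3})$. By compactness, $\operatorname{Re}S'\le1-c$. Thus, for $\nu\in[1/2,1]$,
$$|(w-\nu S(w))-(w'-\nu S(w'))|\ge c|w-w'|.\tag{2.1}$$

Let $m_\nu$ be the Stieltjes transform of the free convolution of $\varphi$ with the semicircle law of variance $\nu$. By [Bi],
$$m_\nu(z)=S(\omega_\nu(z)),\qquad \omega_\nu(z)=z+\nu m_\nu(z).$$
Write $\eta=\operatorname{Im}z$ and $b=\operatorname{Im}\omega_\nu(z)\ge\eta$. By (2.1), $\omega_\nu$ and $m_\nu$ are Lipschitz up to the real axis. Since $\omega_\nu'=(1-\nu S'(\omega_\nu))^{-1}$, we have $c\le\partial_\eta b\le C$. Taking imaginary parts gives
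$$\nu\int\frac{\varphi(u)\,du}{|u-\omega_\nu|^2}=1-\frac\eta b\le1.\tag{2.2}$$

For real $E$, write $\omega_1(E)=x_E+i\pi\rho(E)$. Since $\operatorname{Im}S=\pi\varphi>0$ on $\mathbb R$, we have $\rho>0$. By (2.2) and Cauchy–Schwarz, $|x_E-E|\le1$. The asymptotics of $S$ give, at infinity,
$$x_E=E+O(|E|^{-1}),\qquad \omega_1'(z)=1+O(|z|^{-2}),\qquad \rho(E)=(1+O(E^{-2}))\varphi(x_E).\tag{2.3}$$
In particular, $\rho(E)\asymp\varphi(x_E)\asymp e^{-E^2/2}$ on $\mathbb R$.

### The degrees

Let $U$ be a set of at most $2\ell^2$ vertices. Write $\mathbb P_U$ and $\mathbb E_U$ for conditioning on the edges inside $U$. Under $\mathbb P_U$, the variables $D_x$, $x\in U$, are independent. Each is a sum of $N-|U|$ independent copies of $h_{12}$, shifted by at most $2\ell^2\delta$.

Cramér's theorem for bounded summands [Fe] states the following. A sum of independent centred variables of size $O(\delta)$ and total variance one has upper tail $(1-\Phi(u))(1+O((1+u^3)\delta))$ for $0\le u\le\delta^{-1/3}$. Applying this to both tails for $|u|\le\ell$, and using monotonicity beyond, we obtain
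$$|\mathbb P_U(D_x\le u)-\Phi(u)|\le C\ell^2\delta\,\varphi(u)+e^{-\ell^2/3}\qquad(u\in\mathbb R).\tag{2.4}$$

Call $w$ *admissible* if $|w|\le N$, $\operatorname{Im}w\ge\ell^3\delta$ and $\int\varphi(u)|u-w|^{-2}du\le8$. For such $w$, integration by parts in (2.4) gives
$$\big|\mathbb E_U(D_x-w)^{-1}-S(w)\big|\le C\ell^2\delta,\qquad \mathbb E_U|D_x-w|^{-r}\le C(\operatorname{Im}w)^{2-r}\quad(r\ge2).\tag{2.5}$$

**Lemma 2.1.** The following hold w.o.p.

(a) $|N^{-1}\sum_x(D_x-w)^{-1}-S(w)|\le\ell^5\delta$ for all admissible $w$.

(b) $\#\{x:D_x\in I\}\le C(\ell^2+N|I|\sup_I\varphi)$ for all intervals $I$ with $|I|\ge\ell^3\delta$.

(c) $\max_x|D_x|\le\ell/2$ and $\|W\|\le3$.

*Proof.* Part (c) follows from (2.4) and the standard norm bound [BvH]. For the other parts, take an even $n\in[\ell^2,2\ell^2]$.

For (a), expand the $n$th absolute moment and group the terms by which indices coincide. In each term, condition on the edges among its indices and use (2.5). After summation, a singleton block contributes at most $C\ell^2\delta$. A block of size $r\ge2$ contributes at most $C^rN^{1-r}\delta^{2-r}\le(C\delta)^r$. There are at most $n^n$ partitions, so the moment is at most $(Cn\ell^2\delta)^n$. Apply Markov's inequality on a polynomially fine net.

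For (b), by (2.4) the $n$th factorial moment of the count is at most $(CN|I|\sup_I\varphi+1)^n$. Apply Markov's inequality to the intervals in $[-\ell,\ell]$ with endpoints on a grid of mesh $\ell^3\delta$. ∎

## 3. A local law that reaches the mobility edge

Let $B$ be an independent GOE matrix with off-diagonal variance $1/N$. Fix $0\le s\le t\le\ell^{-2}$, and set
$$Y=\sqrt{1-t}\,W+\sqrt s\,B,\qquad \nu=1-t+s .$$
Let $G(z)$ be the resolvent of the compression of $D-Y$ to $\mathbf 1^\perp$, extended by $G\mathbf 1=0$. Put
$$m_N=N^{-1}\operatorname{Tr}G,\qquad \omega=\omega_\nu(z),\qquad g_x=(D_x-\omega)^{-1},\qquad\varepsilon=\ell^{-10},$$
$$\mathcal D=\{z:\ |\operatorname{Re}z|\le\ell,\ \ 0<\eta\le N^{1/4},\ \ b\ge\ell^{20}\delta,\ \ N\eta b\ge\ell^{40}\}.$$

**Theorem 3.1.** W.o.p., for all $z\in\mathcal D$ and all vertices $x,y$,
$$|G_{xy}-1_{x=y}g_x|\le\varepsilon b|g_x||g_y|,\qquad |m_N-m_\nu|\le\varepsilon b .$$

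*Proof.* We may condition on $\max|B_{ij}|\le\ell N^{-1/2}$. This preserves independence and centring, and changes variances by $O(N^{-10})$. Then $|Y_{ij}|\le2\delta$. Also $\|B\|\le3$ w.o.p. Put $\beta=\varepsilon^2b$, so that $\beta\ge\delta$ on $\mathcal D$.

**Step 1: bordering.** Add an index $0$ and consider
$$\mathcal M=\begin{pmatrix}0&\mathbf 1^T\\ \mathbf 1&D-Y-z\end{pmatrix}.$$
The lower right block of $\mathcal M^{-1}$ is $G$. With $v=(D-Y)\mathbf 1$, direct substitution shows that the other entries are
$$G_{x0}=\frac{1-(Gv)_x}{N},\qquad G_{00}=\frac{z-\sum_xv_xG_{x0}}N.\tag{3.1}$$

Fix a vertex $k$. A tilde denotes the corresponding object after deleting $k$ from the graph and from $B$, with the same $\delta$ and $\omega$. In particular $\tilde D_x=D_x-h_{kx}$, and (3.1) holds with denominator $N-1$. Put $\tilde m=N^{-1}\operatorname{Tr}\tilde G$.

Write $h_j=h_{kj}$ and $Y_j=Y_{kj}$. The pairs $(h_j,Y_j)$ are independent of each other and of $\tilde{\mathcal M}$. As in [HL], the $k$th minor of $\mathcal M$ is
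$$\tilde{\mathcal M}+\sum_{j\ne k}h_je_je_j^T.$$

**Step 2: the bootstrap hypothesis.** Put $w_x=|\tilde g_x|\le1/b$. Note that $|\tilde g_x-g_x|\le2\delta w_x^2$. Let $\Xi_k(z)$ be the event that
$$\|\tilde v\|\le9\sqrt N,\qquad \max|\tilde D_x|\le\ell,\qquad \sum_xw_x^2\le3N,\qquad |\tilde G_{xy}-1_{x=y}\tilde g_x|\le2\varepsilon b\,w_xw_y\ \ \text{for all }x,y.$$
It is independent of row $k$. The first three conditions hold w.o.p. for all $k$ and $z\in\mathcal D$. This follows from Lemma 2.1, (2.2), and the identities $\tilde D\mathbf 1=\tilde W\mathbf 1$ and $|g_x|^2=\operatorname{Im}g_x/b$.

On $\Xi_k$, the Ward identity gives
$$\frac1N\sum_j|\tilde G_{xj}|^2=\frac{\operatorname{Im}\tilde G_{xx}}{N\eta}\le\frac{2bw_x^2}{N\eta}\le2\beta^2w_x^2.\tag{3.2}$$
Since $w_x\ge cN^{-1/4}$, (3.1) and Cauchy–Schwarz yield
$$|\tilde G_{x0}|\le C\beta w_x,\qquad|\tilde G_{00}|\le C\beta.\tag{3.3}$$

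**Step 3: restoring the row one entry at a time.** Condition on $\tilde{\mathcal M}$ and assume $\Xi_k$. Start with $R=\tilde{\mathcal M}^{-1}$ and $r=-e_0$. For each vertex $j\ne k$ in turn, add $h_je_je_j^T$ to $R^{-1}$ and add $Y_je_j$ to $r$. Track $\psi=Rr$ and $Q=r^TRr$. With $\theta_j=(1+h_jR_{jj})^{-1}$, the rank-one inversion formula gives the exact increments
$$\begin{aligned}
\Delta R_{xy}&=-\theta_jh_jR_{xj}R_{jy},\\
\Delta\psi_x&=\theta_j(Y_j-h_j\psi_j)R_{xj},\\
\Delta Q&=\theta_j\big(2Y_j\psi_j-h_j\psi_j^2+Y_j^2R_{jj}\big).
\end{aligned}$$
Here $R$ and $\psi$ on the right are evaluated before step $j$. Stop the process when one of the following bounds first fails for some vertices $x,y$:
$$|R_{xy}-\tilde G_{xy}|\le\ell^3\beta w_xw_y,\qquad|\psi_x|\le\ell^6\beta w_x.\tag{3.4}$$
They hold initially by (3.3). Before stopping, $|R_{xy}-1_{x=y}\tilde g_x|\le3\varepsilon bw_xw_y$ and $|\psi_j|\le1$. Moreover $\theta_j=1+O(|h_j|w_j)$, where $\delta w_j\le\varepsilon^2$.

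Let $\zeta_j$ be either $h_j$ or $Y_j$. Then $\theta_j\zeta_j$ has size $O(\delta)$, conditional second moment $O(1/N)$, and conditional mean $O(w_j/N)$. Apply Freedman's inequality to the centred part and Cauchy–Schwarz to the means. For predictable coefficients $\alpha_j$, we obtain
$$\frac1N\sum_j|\alpha_j|^2\le K^2,\quad\delta\max_j|\alpha_j|\le K\quad\Longrightarrow\quad\Big|\sum_j\theta_j\zeta_j\alpha_j\Big|\le C\ell^2K\tag{3.5}$$
w.o.p., for all partial sums up to the stopping time. We apply this three times.

* *The matrix $R$.* For $j\notin\{x,y\}$ we have $|R_{xj}R_{jy}|\le9\beta w_xw_yw_j$. The steps $j\in\{x,y\}$ contribute $O(\delta w_xw_y)$. Hence $|R_{xy}-\tilde G_{xy}|\le C\ell^2\beta w_xw_y$.
* *The vector $\psi$.* By (3.2) and (3.4), we may take $K=C\ell^3\beta w_x$. Hence $|\psi_x|\le C\ell^5\beta w_x$. Together with the previous bound, this shows that w.o.p. the process is never stopped.
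* *The scalar $Q$.* The first two terms of $\Delta Q$ sum to $O(\ell^8\beta)$, by (3.5) with $K=C\ell^6\beta$. The last term has conditional mean $\nu\tilde G_{jj}/N+O(\ell^3\beta w_j^2/N)$, conditional variance $O(\delta^2w_j^2/N)$, and size $O(\delta)$. Its sum is therefore $\nu\tilde m+O(\ell^3\beta)$.

Put $\kappa=\ell^8\beta=\ell^{-2}\varepsilon b$. We have shown that w.o.p. on $\Xi_k(z)$, the final values satisfy
$$|R_{xy}-\tilde G_{xy}|\le\kappa w_xw_y,\qquad|\psi_x|\le\kappa w_x,\qquad Q=\nu\tilde m+O(\kappa).\tag{3.6}$$

**Step 4: self-improvement.** Suppose that $\Xi_k(z)$ and (3.6) hold for every $k$. The Schur complement formulas for $\mathcal M$ read
$$G_{kk}=\frac1{D_k-Y_{kk}-z-Q},\qquad G_{kx}=G_{kk}\psi_x,\qquad G_{xy}=R_{xy}+G_{kk}\psi_x\psi_y.$$
By $\Xi_k$ and Lemma 2.1(a), $\tilde m=m_\nu+O(\varepsilon b)$. Thus $|G_{kk}|\le2|g_k|$, and so
$$G_{xy}=\tilde G_{xy}+O(\kappa w_xw_y),\qquad \tilde m=m_N+O(\kappa).$$

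The point $\hat w=z+\nu m_N$ is within $O(\varepsilon b)$ of $\omega$, so it is admissible by (2.2). Furthermore,
$$G_{kk}=(D_k-\hat w)^{-1}+O(\kappa|g_k|^2).$$
Averaging over $k$ and using Lemma 2.1(a) gives $\hat w-\nu S(\hat w)=z+O(\kappa)$. By (2.1), $\hat w=\omega+O(\kappa)$. Consequently
$$m_N-m_\nu=O(\kappa),\qquad G_{xy}-1_{x=y}g_x=O(\kappa|g_xg_y|),\qquad \tilde G_{xy}-1_{x=y}\tilde g_x=O(\kappa w_xw_y).$$
This improves the bootstrap hypothesis by a factor $O(\ell^{-2})$.

**Step 5: continuity.** At $\eta=N^{1/4}$, the Neumann series gives $\tilde G_{xy}-1_{x=y}\tilde g_x=O(\ell\eta^{-2}+(N\eta)^{-1})$. So every $\Xi_k$ holds there w.o.p.

Since $b$ increases with $\eta$, each point of $\mathcal D$ is joined to this line by a vertical segment in $\mathcal D$. On $\mathcal D$ we have $\eta\ge1/N$, so all the quantities above have polynomially bounded Lipschitz constants. Descend each segment along a polynomially fine grid, applying Step 4 at each point. A union bound over a net of $\mathcal D$ finishes the proof. ∎

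## 4. Eigenvectors and Poisson statistics

In this section $s=t=0$. We work on the events of Lemma 2.1 and Theorem 3.1. We also assume $\max|D_x|\le2\sqrt\ell$, which has probability $1-o(1)$ by (2.4). All eigenvalues then satisfy $|\lambda|\le3\sqrt\ell$.

For an eigenpair $(\lambda,u)$ and $z=\lambda+i\eta\in\mathcal D$, the spectral theorem gives
$$u_x^2\le\eta\operatorname{Im}G_{xx}(z)\le\frac{2\eta b}{|D_x-\omega_1(z)|^2}.\tag{4.1}$$
This is the Cauchy profile familiar from deformed Wigner matrices [Be, CEH].

Write $\rho=\rho(\lambda)$ and $\mathcal V_\lambda(r)=\{x:|D_x-x_\lambda|\le r\}$. Suppose $|\lambda|\ge2$, $\ell^3\delta\le r\le1/|\lambda|$ and $R\ge2$. Since $\varphi(x_\lambda+y)\le C\rho e^{2|\lambda||y|}$, Lemma 2.1(b) and a dyadic decomposition give
$$|\mathcal V_\lambda(r)|\le C(\ell^2+N\rho r),\tag{4.2}$$
$$\sum_{x\in\mathcal V_\lambda(R)\setminus\mathcal V_\lambda(r)}\frac1{|D_x-x_\lambda|^2}\le C\Big(\frac{\ell^2}{r^2}+\frac{N\rho}r+N\rho|\lambda|e^{4|\lambda|R}\Big).\tag{4.3}$$
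Finally, $\|(D-\lambda)u\|=\|Wu\|\le3$, so
$$\sum_{x\notin\mathcal V_\lambda(R)}u_x^2\le\frac9{(R-1)^2}.\tag{4.4}$$

### The delocalized phase

Suppose $\rho\ge\ell^{20}\delta$. Take $\eta=\ell^{40}/(N\rho)\le\rho$. Then $z\in\mathcal D$, $b\asymp\rho$, and $|\omega_1(z)-\omega_1(\lambda)|\le C\rho$. So (4.1) gives
$$u_x^2\le\frac{C\ell^{40}}{N\big((D_x-x_\lambda)^2+\rho^2\big)}.$$
Since $\rho^{-2}\asymp e^{\lambda^2}$, this proves the upper bound in (1.1).

If $\lambda^2\le100\log\ell$, the lower bound follows from $\|u\|_\infty^2\ge1/N$. Otherwise take $r=\ell^{42}\rho$ and $R=10$. By (4.3), the squared norm of $u$ on $\mathcal V_\lambda(R)\setminus\mathcal V_\lambda(r)$ is at most
$$C\ell^{40}\Big(\frac{\ell^2}{Nr^2}+\ell^{-42}+\rho|\lambda|e^{40|\lambda|}\Big)=o(1).$$
By (4.4), at least half of the squared norm lies on $\mathcal V_\lambda(r)$. By (4.2), this set has at most $C\ell^{42}N\rho^2$ elements. This proves the lower bound, and hence the eigenvector statement in Theorem 2(a).

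### The localized phase

Suppose that
$$d\ge N^a,\qquad\rho<\ell^{20}\delta,\qquad N\rho\delta\le\ell^{21}.\tag{4.5}$$
Take $\eta=\ell^{20}\delta$, $r_0=\ell^{63}\delta$ and $R=a\sqrt\ell/48$. Then $z\in\mathcal D$ and $b\asymp\eta$. Outside $\mathcal V_\lambda(r_0)$, (4.1) gives $u_x^2\le C\ell^{40}\delta^2|D_x-x_\lambda|^{-2}$. By (4.3) and (4.4),
$$\sum_{x\notin\mathcal V_\lambda(r_0)}u_x^2\le C\big(\ell^{-84}+\ell^{-2}+\ell^{62}N^{-a/4}+R^{-2}\big)=O(1/\ell).\tag{4.6}$$
By (4.2), $|\mathcal V_\lambda(r_0)|\le C\ell^{84}$. This proves the eigenvector statement in Theorem 2(b).

For fixed $p$ we have $N\delta^2\asymp1$, so $\rho<\ell^{20}\delta$ already implies (4.5). In that case both $\|u\|_\infty^2$ and $\min\{1,e^{\lambda^2}/N\}$ lie in $[\ell^{-85},1]$. This completes the proof of Theorem 1(a).

For Theorem 1(b), let $J=\lfloor1/a\rfloor$. Suppose $\lambda^2\ge(1+a)\ell$ and $|\mathcal V_\lambda(r_0)|>J$. Then $J+1$ of the $D_x$ lie within $2r_0$ of each other, and all have modulus at least $\sqrt{(1+a)\ell}-2$. By (2.4), the expected number of such tuples is at most
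$$N^{J+1}\big(N^{-(1+a)/2+o(1)}\big)^{J+1}r_0^J=N^{(1-a(J+1))/2+o(1)}=o(1).$$
Together with (4.6), this proves Theorem 1(b).

### Poisson statistics

Let $E$ be as in Theorem 2(b), and now write $\rho=\rho(E)$. Then $N\rho\delta\le\ell^{-64}$, so $r_0=o(1/(N\rho))$. Put $X_x=N\rho(D_x-x_E)$.

By (2.3) and $N\rho/|E|\to\infty$, we have $\varphi=(1+o(1))\rho$ within distance $O(1/(N\rho))$ of $x_E$. Thus (2.4) gives, for fixed bounded intervals $I_1,\dots,I_n$,
$$N^n\,\mathbb P(X_1\in I_1,\dots,X_n\in I_n)\to\prod_j|I_j|.$$
By the method of factorial moments, $\{X_x\}$ converges to the Poisson process of intensity one. In particular, with probability $1-o(1)$, its points in any fixed window are separated by more than $10N\rho r_0$. We match these points with the eigenvalues.

Let $\lambda=E+O(1/(N\rho))$ be an eigenvalue. It satisfies (4.5). By (4.6) and the separation, $\mathcal V_\lambda(r_0)$ consists of one vertex $x$, and $u_x^2=1-o(1)$. By (2.3), $X_x=N\rho(\lambda-E)+o(1)$. Two orthogonal eigenvectors cannot both be concentrated on $x$, so this assignment is injective.

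Conversely, suppose $X_x=O(1)$. Choose $\mu$ with $x_\mu=D_x$, and put $\eta=\ell^{20}\delta\gg\rho$. By (2.3), $\omega_1(\mu+i\eta)=D_x+i\eta+o(\eta)$. Theorem 3.1 then gives
$$\sum_{(\lambda,u)}\frac{\eta^2u_x^2}{(\lambda-\mu)^2+\eta^2}=\eta\operatorname{Im}G_{xx}(\mu+i\eta)=1-o(1),$$
where the sum runs over an eigenbasis. Hence some eigenvalue lies within $\eta$ of $\mu$, and that eigenvalue is assigned to $x$.

On bounded windows, $\mathcal P_E$ is therefore obtained from $\{X_x\}$ by displacements of size $o(1)$. This proves Theorem 2(b), and with it Theorem 1(d). ∎

## 5. Dyson Brownian motion at low density

We use the following form of the main theorem of [LSY].

> Let $V$ be a deterministic $n\times n$ diagonal matrix with $\|V\|\le1$ and normalized Stieltjes transform $m_V$. Let $\alpha>0$ be fixed, and let $n^{\alpha-1}\le g\le n^{-\alpha}$ and $\Gamma\le n^{-\alpha}$. Assume $c\le\operatorname{Im}m_V(E+i\eta)\le C$ for $|E|\le\Gamma$ and $g\le\eta\le10$. Let $gn^\alpha\le\tau\le n^{-\alpha}\Gamma^2$. Then at any energy $|E|\le\Gamma/2$, the local correlation functions of $V+\sqrt\tau\,\mathrm{GOE}_n$, rescaled by the free convolution density, converge to those of $\mathrm{Sine}_1$.

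Here $\mathrm{GOE}_n$ has off-diagonal variance $1/n$. The hypothesis requires comparable density on all scales, which fails in a Gaussian tail. The next proposition removes that requirement. It is stated in units of the level spacing, and the dimension is arbitrary.

**Proposition 5.1.** Let $\sigma\to\infty$ and $k=\sigma^{20}$. Let $(a_i)$ be a finite deterministic family of reals, and put $\mathsf m(\zeta)=\sum_i(a_i-\zeta)^{-1}$. Assume
$$\operatorname{Im}\mathsf m(\zeta)=\pi+o(1)\quad\text{uniformly for }|\operatorname{Re}\zeta|\le k,\ \ \sigma\le\operatorname{Im}\zeta\le k.$$
Let $X$ be a GOE matrix with off-diagonal variance one. Let $x_*=-\sigma^2\operatorname{Re}\mathsf m(ik)+O(\sigma^2)$ be deterministic. Then the eigenvalue process of $\operatorname{diag}(a_i)+\sigma X-x_*$ converges to $\mathrm{Sine}_1$.

*Proof.* Call $i$ *near* if $|a_i|\le k$, and *far* otherwise. Let $n$ be the number of near indices. Let $A_1$ and $A_2$ be the near and far diagonal blocks of $\operatorname{diag}(a_i)+\sigma X$. Termwise comparison with $\operatorname{Im}\mathsf m(ik)=\sum_i k/(a_i^2+k^2)$ gives
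$$n\le Ck,\qquad\sum_{\rm far}a_i^{-2}\le C/k,\qquad\sum_{\rm far}a_i^{-1}=\operatorname{Re}\mathsf m(ik)+O(1).\tag{5.1}$$
Put $x^0=-\sigma^2\sum_{\rm far}a_i^{-1}$, so that $x_*=x^0+O(\sigma^2)$.

**The near block.** For $|\operatorname{Re}\zeta|\le k/2$, the far indices contribute $O(\operatorname{Im}\zeta/k)$ to $\operatorname{Im}\mathsf m(\zeta)$. Taking $\zeta=ic_0k$ with $c_0$ small shows that $n\asymp k$.

Let $V=n^{-1}\operatorname{diag}(a_i)_{\rm near}$, so that $m_V(\zeta)=\sum_{\rm near}(a_i-n\zeta)^{-1}$. Choose
$$g=\sigma/n,\qquad\Gamma=n^{-1/10},\qquad\tau=\sigma^2/n.$$
For $|E|\le\Gamma$ and $g\le\eta\le c$ we have $\operatorname{Im}m_V(E+i\eta)=\pi+o(1)+O(\eta)$. For $c\le\eta\le10$ it is of order one, because $\|V\|\le1$. So the quoted theorem applies to $A_1/n$.

We check that the free convolution density is $1+o(1)$ for $|E|\le\Gamma/2$. It equals $\operatorname{Im}m_V(\zeta)/\pi$, where $\zeta=E+\tau m_V(\zeta)$. As in (2.2), $\tau n^{-1}\sum_i|V_i-\zeta|^{-2}\le1$. This implies $|\zeta-E|\le\sqrt\tau=o(\Gamma)$. It also implies $\operatorname{Im}\zeta>g$, since otherwise the left side would be at least $c\tau/g\to\infty$. Hence $\operatorname{Im}m_V(\zeta)=\pi+o(1)$.

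Therefore the correlation functions of $A_1-x$ converge to those of $\mathrm{Sine}_1$ for any deterministic sequence with $|x|\le n^{9/10}/2$. This implies convergence in distribution, since $\mathrm{Sine}_1$ is determined by its correlation functions. It also implies that unit intervals in this range contain $O(1)$ eigenvalues in expectation, uniformly.

Consequently, for deterministic $x=O(\sigma^2)$,
$$\operatorname{Tr}|A_1-x|^{-1}\le k^{1/5}\quad\text{with probability }1-o(1).\tag{5.2}$$
Indeed, with probability $1-o(1)$ no eigenvalue lies within $1/\log n$ of $x$. The other eigenvalues within distance $n^{9/10}/4$ contribute $O(\log n)$ in expectation. The rest contribute at most $4n^{1/10}$.

**The far block.** We use a random characteristic, as in [vSW]. Let $X(u)$ be symmetric matrix Brownian motion with $X(\sigma^2)=\sigma X_{22}$. Define
$$R_u=\big(\operatorname{diag}(a_i)_{\rm far}+X(u)-\gamma_u\big)^{-1},\qquad d\gamma_u=-\operatorname{Tr}R_u\,du,\qquad\gamma_0=0,$$
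and stop when $\operatorname{Tr}R_u^2$ reaches $\Theta=k^{-9/10}$. Itô's formula gives
$$dR=-R\,dX\,R+R^3\,du.$$

The drift of $\operatorname{Tr}R^2$ is $3\operatorname{Tr}R^4+(\operatorname{Tr}R^2)^2\le4\Theta^2$. By (5.1), the probability of stopping before time $\sigma^2$ is at most $(C/k+4\sigma^2\Theta^2)/\Theta=o(1)$.

The process $\operatorname{Tr}R$ has drift at most $\Theta^{3/2}$ in modulus, and quadratic variation rate at most $2\Theta^2$. By Doob's inequality, $\sup_u|\operatorname{Tr}R_u-\operatorname{Tr}R_0|\le k^{-4/5}$ with probability $1-o(1)$. In particular $\gamma_{\sigma^2}=x^0+o(1)$.

On these events, $A_2$ has no eigenvalue within $\Theta^{-1/2}/2\gg\sigma^2$ of $x^0$. For $x=O(\sigma^2)$, the resolvent $R(x)=(A_2-x^0-x)^{-1}$ satisfies
$$\operatorname{Tr}R(x)^2\le2\Theta,\qquad x^0+\sigma^2\operatorname{Tr}R(x)=O(\sigma^2k^{-4/5}+\sigma^4\Theta)=O(k^{-7/10}).\tag{5.3}$$

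**Eliminating the far block.** The Schur complement of the far block in $\operatorname{diag}(a_i)+\sigma X-x^0-x$ is $A_1-x-Z$, where
$$Z=x^0+\sigma^2X_{12}R(x)X_{21}.$$
Condition on $A_1$ and $A_2$. By (5.3) and the orthogonal invariance of $X_{12}$, each entry of $Z$ in an eigenbasis of $A_1$ has second moment $O(k^{-7/10})$. On the event (5.2), therefore,
$$\mathbb E\,\big\||A_1-x|^{-1/2}Z|A_1-x|^{-1/2}\big\|_{\rm HS}^2\le Ck^{-7/10+2/5}=o(1).$$
So with probability $1-o(1)$, the matrices $A_1-x-Z$ and $A_1-x$ have the same inertia.

Inertia is additive under Schur complementation, and the inertia of $A_2-x^0-x$ is constant for $x=O(\sigma^2)$. Hence, for any finite collection of intervals with deterministic endpoints of size $O(\sigma^2)$, the eigenvalue counts of $\operatorname{diag}(a_i)+\sigma X-x^0$ and of $A_1$ agree with probability $1-o(1)$. The proposition follows. ∎

## 6. GOE statistics

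Write $\rho=\rho(E)$ and assume $\rho\ge\ell^K\delta$, where $K$ is a large absolute constant. This follows from the hypothesis of Theorem 2(a). The exponents $C$ below do not depend on $K$. Set
$$\sigma=\ell^{50},\qquad t=\frac{\sigma^2}{N\rho^2}\le\ell^{-2},\qquad H_s=D-\sqrt{1-s}\,W-\sqrt s\,B\quad(0\le s\le t).$$
Spectra and resolvents always refer to compressions to $\mathbf 1^\perp$. Theorem 3.1 applies to each $H_s$ with $\nu=1$.

### 6.1 Universality at time $t$

Let $\mu_i$ be the eigenvalues of $D-\sqrt{1-t}\,W$. Theorem 3.1 applies to this matrix with $\nu=1-t$. Put
$$z_*=E+tm_1(E),\qquad E_0=\operatorname{Re}z_*,\qquad a_i=N\rho(\mu_i-E_0).$$
The point $w=\omega_1(E)$ solves $w-\nu S(w)=z_*$. By (2.1), $\omega_\nu(z_*)=\omega_1(E)$ and $m_\nu(z_*)=m_1(E)$.

Let $\zeta$ be in the range of Proposition 5.1, and put $z=E_0+\zeta/(N\rho)$. Then $|z-z_*|\le C\sigma^{20}/(N\rho)=o(\rho)$. Thus $b=(\pi+o(1))\rho$ and $z\in\mathcal D$. So w.o.p., uniformly in $\zeta$,
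$$\mathsf m(\zeta)=m_N(z)/\rho=m_1(E)/\rho+o(1).$$

The compression of $B$ is a GOE matrix independent of the graph. Hence the spectrum of $N\rho(H_t-E)$ has the law of that of $\operatorname{diag}(a_i)+\sigma X-x_*$, where
$$x_*=N\rho(E-E_0)=-\sigma^2\operatorname{Re}m_1(E)/\rho.$$
Proposition 5.1, applied conditionally on the graph, shows that this spectrum converges to $\mathrm{Sine}_1$.

### 6.2 The observable and its derivatives

Fix a real $f\in C_c^\infty(\mathbb R)$ and put $\upsilon=\ell^{-41}$. For a symmetric matrix $A$ with compressed resolvent $G_A$, define
$$\mathcal Z(A)=\frac1{\pi N\rho}\int f(x)\operatorname{Im}\operatorname{Tr}G_A\Big(E+\frac{x+i\upsilon}{N\rho}\Big)dx,\qquad F(A)=e^{i\mathcal Z(A)}.$$
Thus $\mathcal Z$ is the linear statistic of $f$ convolved with the Poisson kernel of width $\upsilon$. This convolution differs from $f(x)$ by $O(\upsilon/(1+x^2))$.

By Theorem 3.1 at height $\eta_0=\ell^{40}/(N\rho)$, the rescaled eigenvalues $y_i$ of $H_s$ satisfy $\sum_i(1+y_i^2)^{-1}\le C\ell^{40}$ w.o.p. So $\mathcal Z(H_s)=\sum_if(y_i)+o(1)$ w.o.p. Convergence of characteristic functionals implies convergence of point processes, so it remains to prove
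$$\mathbb EF(H_t)-\mathbb EF(H_0)=o(1).\tag{6.1}$$

Let $\partial_{ij}$ be the derivative in the direction $\Delta_{ij}=e_ie_j^T+e_je_i^T$, where $i=j$ is allowed. The matrix $\sum_j\Delta_{ij}=e_i\mathbf 1^T+\mathbf 1e_i^T$ has zero compression, so
$$\sum_j\partial_{ij}F=0.\tag{6.2}$$

**Lemma 6.1.** Let $|U|\le8$, and let $\pi_1,\dots,\pi_n$ be pairs of vertices in $U$, with $1\le n\le3$. Put
$$F^*=\sup_V|\partial_{\pi_1}\cdots\partial_{\pi_n}F(H_s+V)|,$$
where $V$ ranges over symmetric matrices supported on $U\times U$ with entries of modulus at most $\delta$. If $n=1$, or if each pair consists of two distinct vertices, then $\mathbb E_UF^*\le\ell^C\rho$. If $n=2$, then in all cases $\mathbb E_UF^*\le\ell^C$.

*Proof.* Put $\hat g_x=(D_x-\omega_1(E))^{-1}$ and $w_x=|\hat g_x|\le1/\rho$. We claim that w.o.p., at all spectral parameters appearing in $\mathcal Z$, the resolvent of $H_s+V$ satisfies
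$$|G_{xy}-1_{x=y}\hat g_x|\le C\ell^{81}\rho\,w_xw_y.\tag{6.3}$$
For $V=0$ at height $\eta_0$, Theorem 3.1 gives this without the factor $\ell^{81}$. To descend to height $\ell^{-81}\eta_0$, integrate the bound
$$|\partial_\eta G_{xy}|=|(G^2)_{xy}|\le\eta^{-1}(\operatorname{Im}G_{xx}\operatorname{Im}G_{yy})^{1/2},\tag{6.4}$$
using that $\eta\operatorname{Im}G_{xx}$ increases with $\eta$. Adding $V$ changes $G$ by $-GTG$, where $T=(1+VG_{UU})^{-1}V$ is supported on $U\times U$ and has entries $O(\delta)$. The change in $G_{xy}$ is $O(\ell^{162}\delta w_xw_y)$, which is at most $\rho w_xw_y$. This proves (6.3).

By (6.3) and (6.4), $(N\rho)^{-1}|(G^2)_{xy}|\le\ell^C\rho w_xw_y$. Each derivative of $\mathcal Z$ is an integral of a sum of products of one such factor and entries of $G$. Hence $F^*$ is at most $\ell^C$ times a bounded sum of products of $n$ factors. Each factor has two vertex slots and is one of the following:

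* type I: $\rho w_xw_y$, with slots $x,y$;
* type II: $w_x$, with slots $x,x$.

At least one factor has type I. The $2n$ slots are filled by the endpoints of $\pi_1,\dots,\pi_n$.

Suppose each pair has distinct endpoints. Then a vertex fills at most three slots. Its weight has exponent three only if it fills three slots of type I. Let $v\in\{0,1,2\}$ be the number of such vertices. The number of type I factors is at least $\max\{1,\lceil3v/2\rceil\}=v+1$. By conditional independence and (2.5), the product has conditional expectation at most $C\rho^{v+1}\rho^{-v}=C\rho$.

For arbitrary pairs, use $\mathbb E_Uw_xw_y\le C$ when $n=1$. When $n=2$, bound each factor by $\max_Uw_x$.

Finally, the event where (6.3) fails is negligible. Indeed, $F^*$ is polynomially bounded, and each configuration of edges inside $U$ has probability at least $N^{-28}$. ∎

### 6.3 Integration by parts at fixed degrees

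From now on, $F$ and its derivatives are evaluated at $H_s$. Write $\bar a=1-a$ and $\chi_e=a_e-p$. For distinct $i,j,k,l$, put
$$I=a_{ij}a_{kl}\bar a_{il}\bar a_{kj},\qquad I'=\bar a_{ij}\bar a_{kl}a_{il}a_{kj},\qquad J_{ijkl}=I-I',$$
$$\xi=\Delta_{ij}+\Delta_{kl}-\Delta_{il}-\Delta_{kj}.$$
The *switching* $\tau$ exchanges the configurations $I=1$ and $I'=1$ on these four edges, and otherwise does nothing. It preserves the law of the graph and all degrees. On $\{I=1\}$ it changes $H_s$ to $H_s+\sqrt{1-s}\,\delta\xi$. For any integrable $\Psi$,
$$\mathbb E[J_{ijkl}\Psi]=\mathbb E[I(\Psi-\Psi\circ\tau)]=\tfrac12\mathbb E[J_{ijkl}(\Psi-\Psi\circ\tau)].\tag{6.5}$$

**Lemma 6.2.** Let $T\subset\{ij,kl,il,kj\}$ and $\chi_T=\prod_{e\in T}\chi_e$. For $n=1,2$ and $|T|\ge3-n$,
$$|\mathbb E[\chi_T\,\partial_\xi^nF]|\le\ell^Cp^{|T|}\delta^{3-n}\rho.$$

*Proof.* Choose $3-n$ edges of $T$. Assign to them disjoint sets $\mathcal U_e$ of $\lfloor N/3\rfloor$ vertices, avoiding $i,j,k,l$. For a chosen edge $e=xy$, let $\bar J_e$ be the average of $J_{xyk'l'}/(pq)$ over distinct $k',l'\in\mathcal U_e$.

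W.o.p., the averages of $a_{k'l'}\bar a_{xl'}\bar a_{k'y}$ and $\bar a_{k'l'}a_{xl'}a_{k'y}$ are $pq^2(1+O(\ell\delta))$ and $p^2q(1+O(\ell\delta))$, respectively. To see this, apply Bernstein's inequality first to the neighbourhoods of $x$ and $y$ in $\mathcal U_e$, and then to the edges inside $\mathcal U_e$. Since $\chi_e=qa_e-p\bar a_e$, we get
$$\chi_e=\bar J_e+\chi_er_e,$$
where $r_e=O(\ell\delta)$ w.o.p., and $r_e$ is always polynomially bounded.

Substitute this for each chosen edge and expand. A switching associated with one chosen edge leaves unchanged all factors associated with the other edges of $T$. The switchings for two different chosen edges commute. We may therefore apply the last expression in (6.5) to each factor $J$. Each application gives a factor $O(\delta)$ and one more off-diagonal derivative of $F$. Each factor $r_e$ gives $O(\ell\delta)$.

At most three derivatives occur, and at most eight vertices are involved. The remaining weight is a product of $|T|$ factors of the form $|J|/(pq)$ or $|\chi_e|$. These depend on disjoint sets of edges among those vertices, and each has mean $2pq$. Lemma 6.1 completes the proof. ∎

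**Lemma 6.3.** For $i\ne j$,
$$\mathbb E[h_{ij}\partial_{ij}F]+\frac{\sqrt{1-s}}N\,\mathbb E\,\partial_{ij}^2F=O(\ell^C\delta\rho/N).$$

*Proof.* Apply (6.5) with $\Psi=\partial_\xi F$. Taylor's formula and Lemma 6.1 give
$$\mathbb E[J_{ijkl}\partial_\xi F]=-\sqrt{1-s}\,\delta\,\mathbb E[I\partial_\xi^2F]+O(\ell^Cp^2\delta^2\rho).$$
Expand $I$ and $J_{ijkl}$ in the monomials $\chi_T$. Every coefficient $c_T$ satisfies $|c_T|p^{|T|}\le2p^2$. The constant term of $I$ is $p^2q^2$. The constant term of $J_{ijkl}$ vanishes, and its linear part is $pq(\chi_{ij}+\chi_{kl}-\chi_{il}-\chi_{kj})$. By Lemma 6.2, all other terms are absorbed in the error.

Multiply by $\delta/(pq)$ and use $\delta^2pq=1/N$. This gives
$$\mathbb E[(h_{ij}+h_{kl}-h_{il}-h_{kj})\partial_\xi F]+\frac{\sqrt{1-s}}N\mathbb E\,\partial_\xi^2F=O(\ell^C\delta\rho/N).$$
By exchangeability of the vertices, one $\partial_\xi$ in each term may be replaced by $4\partial_{ij}$.

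It remains to bound the cross terms $\mathbb E[h_e\partial_{ij}F]$ and $\mathbb E[\partial_e\partial_{ij}F]$ for $e\in\{kl,il,kj\}$. In each case one of $i,j$ does not occur in $e$. Sum over all values of that index. By (6.2) the sum vanishes, and by exchangeability all but at most three of its terms equal the cross term. Bounding the exceptional terms by Lemma 6.1 gives
$$\mathbb E[h_e\partial_{ij}F]=O(\ell^C\delta\rho/N),\qquad\mathbb E[\partial_e\partial_{ij}F]=O(\ell^C/N).$$
Since $1/N\le\delta\rho$, the lemma follows. ∎

### 6.4 Conclusion

Gaussian integration by parts in $B$ gives
$$\frac d{ds}\mathbb EF(H_s)=\frac12\sum_{i<j}\Big(\frac{\mathbb E[h_{ij}\partial_{ij}F]}{\sqrt{1-s}}+\frac{\mathbb E\,\partial_{ij}^2F}N\Big)+\frac1{4N}\sum_i\mathbb E\,\partial_{ii}^2F.$$
By Lemmas 6.3 and 6.1, this is $O(\ell^CN\delta\rho)$. Integrating up to $t=\ell^{100}/(N\rho^2)$ yields
$$|\mathbb EF(H_t)-\mathbb EF(H_0)|=O(\ell^{C+100}\delta/\rho)=O(\ell^{C+100-K}).$$
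For large $K$ this proves (6.1), so $\mathcal P_E\to\mathrm{Sine}_1$. This completes the proof of Theorem 2(a), and with it Theorem 1(c). ∎

## References

[ABL] A. Aggarwal, C. Bordenave, P. Lopatto, *Mobility edge for Lévy matrices*, arXiv:2210.09458.

[ADK] J. Alt, R. Ducatez, A. Knowles, *Delocalization transition for critical Erdős–Rényi graphs*, Comm. Math. Phys. 388 (2021); *Localized phase for the Erdős–Rényi graph*, Comm. Math. Phys. 405 (2024).

[BvH] A. Bandeira, R. van Handel, *Sharp nonasymptotic bounds on the norm of random matrices with independent entries*, Ann. Probab. 44 (2016).

[BHKY] R. Bauerschmidt, J. Huang, A. Knowles, H.-T. Yau, *Bulk eigenvalue statistics for random regular graphs*, Ann. Probab. 45 (2017).

[Be] L. Benigni, *Eigenvectors distribution and quantum unique ergodicity for deformed Wigner ensemble*, Ann. Inst. H. Poincaré Probab. Statist. 56 (2020).

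[Bi] P. Biane, *On the free convolution with a semi-circular distribution*, Indiana Univ. Math. J. 46 (1997).

[BDJ] W. Bryc, A. Dembo, T. Jiang, *Spectral measure of large random Hankel, Markov and Toeplitz matrices*, Ann. Probab. 34 (2006).

[CLO1] A. Campbell, K. Luh, S. O'Rourke, *Extreme eigenvalues of Laplacian random matrices with Gaussian entries* (with an appendix by S. Arenas-Velilla and V. Pérez-Abreu), Electron. J. Probab. 30 (2025).

[CLO2] A. Campbell, K. Luh, S. O'Rourke, *Universality for the extreme eigenvalues of Laplacian random matrices*, arXiv:2610.09076.

[CLNW] N. Christoffersen, K. Luh, H. Nguyen, J. Wang, *Eigenvalue gaps of the Laplacian of random graphs*, arXiv:2501.00234.

[CEH] G. Cipolloni, L. Erdős, J. Henheik, *On a Rosenzweig–Porter-type model*, arXiv:2607.02446.

[Fe] W. Feller, *Generalization of a probability limit theorem of Cramér*, Trans. Amer. Math. Soc. 54 (1943).

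[Fr] D. Freedman, *On tail probabilities for martingales*, Ann. Probab. 3 (1975).

[HK] J. Henheik, A. Knowles, *Bernoulli flow for Erdős–Rényi graphs*, arXiv:2609.15566.

[HL] J. Huang, B. Landon, *Spectral statistics of sparse Erdős–Rényi graph Laplacians*, arXiv:1510.06390.

[LSY] B. Landon, P. Sosoe, H.-T. Yau, *Fixed energy universality of Dyson Brownian motion*, Adv. Math. 346 (2019); arXiv:1609.09011.

[LL] S. Liu, P. Lopatto, *Mobility edge for the Anderson model on random regular graphs*, arXiv:2603.14230.

[vSW] P. von Soosten, S. Warzel, *Random characteristics for Wigner matrices*, Electron. Commun. Probab. 24 (2019).
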